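\documentclass{amsart}
\usepackage{amssymb,amsmath,amsfonts,amsthm}

\newtheorem{thm}[subsection]{Theorem}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{cor}[subsection]{Corollary}
\newtheorem{prop}[subsection]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[subsection]{Remark}

\newcommand{\A}{\mathbb{A}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\n}{\mathfrak{n}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Sat}{Sat}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title[Fields cut out by automorphic Galois representations]{On the number fields cut out by automorphic Galois representations}
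\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a totally real field $F$, we show that the Galois representations attached to Hilbert--Siegel cusp forms with Eisenstein reduction generate the entire maximal pro-$p$ extension of $F(\mu_{2p})$ with given ramification. As a consequence, every supersolvable number field is cut out by regular algebraic cusp forms over $\Q$. Over an arbitrary number field, we prove a reciprocity law for $p$-extensions in terms of the mod $p$ cohomology of general linear groups.
\end{abstract}
\maketitle

\section{Introduction}

This note asks which number fields can be reached by the Galois representations attached to cohomological automorphic forms. For $\GL_1/\Q$ the answer is the Kronecker--Weber theorem. When all ranks are allowed, one expects to obtain every number field. We prove this for a class of fields which includes all supersolvable ones, and in the Eisenstein case we determine exactly which field is obtained.

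The Galois representations in question were constructed, for $\GL_n$ over a totally real or CM field, by Harris, Lan, Taylor and Thorne~\cite{HLTT} and by Scholze~\cite{scholze}, who also treats torsion classes. They are far from arbitrary: Caraiani and Le Hung~\cite{CLH} proved that, over a totally real field, complex conjugation always has trace $0$ or $\pm1$. The conjecture of Ash and Sinnott~\cite{AS} says, roughly, that modulo $p$ there is no further obstruction. Since this parity condition can always be arranged by adding characters, the conjecture leads to the expectation above.

Several methods produce prescribed fields from automorphic forms. The Eisenstein congruences of Ribet~\cite{ribet} and Mazur--Wiles~\cite{MW} give abelian extensions of cyclotomic fields. Chenevier and Clozel~\cite{CC} use cusp forms of growing rank to realize arbitrary \emph{local} extensions. Automorphic induction~\cite{AC} of a Hecke character of $L$ down to $\Q$ can be regular algebraic only if $L$ is CM or $\Q$, so it reaches only abelian extensions of CM fields. In particular, although Artin representations with nilpotent image are automorphic by~\cite{AC}, the corresponding forms are not cohomological.

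Fix a prime $p$ and an isomorphism $\mathbb{C}\simeq\bar\Q_p$. Let $F$ be a number field, let $S$ be a finite set of finite places containing those above $p$, and let $G_{F,S}$ be the Galois group of the maximal extension of $F$ unramified at the finite places outside $S$. Put $E=F(\mu_{2p})$, and let $E_S(p)$ be the maximal pro-$p$ extension of $E$ unramified outside $S$. Whenever cusp forms on symplectic groups are involved, we assume:
\begin{itemize}
\item[$(*)$] $F$ is totally real, and $S$ consists of the places above a finite set of rational primes which contains $p$, the primes ramified in $F$, and at least one prime other than $p$.
\end{itemize}
By an \emph{eigenform} we then mean a cuspidal Hilbert--Siegel form for $\Sp_{2n}/F$, for some $n\geq1$, of parallel scalar weight greater than $n$, which has full level and is a Hecke eigenvector at every $v\notin S$. An eigenform $f$ has a Galois representation
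\[\sigma_f:G_{F,S}\to\GL_{2n+1}(\bar\Q_p)\]
(Corollary V.1.7 of~\cite{scholze}), and $a_v(f):=\tr\sigma_f(\Frob_v)$ is a Hecke eigenvalue of $f$. We call $f$ \emph{Eisenstein} if $\sigma_f(G_{E,S})$ is a pro-$p$ group, that is, if the semisimplified reduction of $\sigma_f$ is a sum of powers of the cyclotomic character. The field \emph{cut out} by a representation is the fixed field of its kernel.

\begin{thm}\label{thm: fields}
Assume $(*)$.
\begin{enumerate}
\item The compositum of $E$ and the fields cut out by the $\sigma_f$, for $f$ Eisenstein, is equal to $E_S(p)$.
\item The compositum of $E$ and the fields cut out by all the $\sigma_f$ contains every abelian extension of $E_S(p)$ unramified outside $S$.
\end{enumerate}
\end{thm}

\begin{rem}
The parity condition of~\cite{CLH} thus leaves no trace on the compositum. For example, the whole $p$-class field tower of $F$, which is totally real for $p>2$ and may be infinite, is cut out by Eisenstein eigenforms.
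\end{rem}

\begin{cor}\label{cor: KW}
Let $L_0$ be a totally real or CM field which is Galois and solvable over $\Q$. Let $L_1/L_0$ be a finite Galois $p$-extension and $L/L_1$ a finite abelian extension. Then $L$ is contained in the compositum of the fields cut out by the $p$-adic Galois representations of finitely many regular $L$-algebraic cuspidal automorphic representations of general linear groups over $\Q$.
\end{cor}

Letting $p$ vary, we obtain every nilpotent extension of $L_0$. This includes every Galois number field whose Galois group has nilpotent commutator subgroup, and hence every supersolvable one.

The proof shows more: the Hecke eigenvalues determine how primes decompose. In terms of torsion classes, this makes sense over any number field, even though no Galois representations are available in that generality. A \emph{level} for $\GL_n/F$ will be a neat compact open subgroup $K=K_S\times\prod_{v\notin S}\GL_n(\mathcal O_{F_v})$ of $\GL_n(\A_{F,f})$. Its locally symmetric space is
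\[X_K=\GL_n(F)\backslash\bigl(\GL_n(F_\infty)/\R_{>0}K_\infty\times\GL_n(\A_{F,f})/K\bigr),\]
with $K_\infty$ a maximal compact subgroup. For $v\notin S$ let $q_v$ be the norm of $v$, and let $T_{v,i}$ be the double coset of $\mathrm{diag}(\varpi_v,\dots,\varpi_v,1,\dots,1)$, with $i$ uniformizers.

\begin{thm}\label{thm: reciprocity}
Let $F$ be any number field, let $L/F$ be a finite Galois extension with $E\subset L\subset E_S(p)$, and let $\delta>0$. Let $\mathcal P$ be the set of places $v\notin S$ which split completely in $E$. There are a subset $\mathcal Z\subset\mathcal P$ of relative density less than $\delta$, an integer $k$, and finitely many levels $K_i$ for groups $\GL_{n_i}/F$, with the following properties.
\begin{enumerate}
\item Let $v\in\mathcal P\setminus\mathcal Z$ and $v'\in\mathcal P$ satisfy $q_v\equiv q_{v'}\pmod{p^k}$. If $T_{v,1}$ and $T_{v',1}$ act in the same way on each $H^*(X_{K_i},\F_p)$, then $\Frob_v$ and $\Frob_{v'}$ are conjugate in $\Gal(L/F)$.
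\item If $(*)$ holds, there are finitely many Eisenstein eigenforms $f_j$ such that the hypothesis on $T_{v,1}$ and $T_{v',1}$ may be replaced by the congruences $a_v(f_j)\equiv a_{v'}(f_j)\pmod{p^k}$.
\end{enumerate}
\end{thm}

\begin{rem}
These results fall short of the full expectation. They do not reach all solvable fields, they say nothing about non-solvable ones, and they do not assert that a given characteristic $0$ representation is automorphic. Theorem~\ref{thm: fields}, Corollary~\ref{cor: KW} and Theorem~\ref{thm: reciprocity}(2) use Arthur's classification~\cite{arthur}, through the existence of $\sigma_f$, in the same way as~\cite{scholze} and~\cite{CLH}. Theorem~\ref{thm: reciprocity}(1) does not.
\end{rem}

The idea is to replace the missing regular Hecke characters of a non-CM field by a character in characteristic $p$. A finite subextension $L$ of $E_S(p)/E$ has many $\Z_p$-extensions, and these give a character $\chi$ with values in $\F_p[[t_1,\dots,t_r]]^\times$ whose induction to $F$ remembers $L$. We show that $\Ind\chi$ occurs in the mod $p$ cohomology of $\GL_{[L:F]}/F$. Scholze's congruences then force every relation between Frobenius traces that holds for cusp forms to hold for $\Ind\chi\oplus(\Ind\chi)^\vee$.

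The induction is performed one radical at a time, by Smith theory. This technique goes back to Ash~\cite{ash92,ash03}, who in~\cite{ash92} treated representations induced from $\Q(\mu_p)$, and we follow the formulation of Treumann and Venkatesh~\cite{TV} through the Brauer homomorphism. Their theorem concerns semisimple groups and eigenvalues in $\bar\F_p$. That is not enough here, because $\chi$ is residually trivial and all the information lies in the deformation. In Section~\ref{smith} we therefore prove a version for $\GL_n$ in families, in which the nilpotent ideals that arise have exponent independent of the level.

A second difficulty is that we work at Eisenstein maximal ideals, so the boundary cannot be removed by localization. We deal with it in Section~\ref{boundary}, by using only relations which are linear in the traces and hence compatible with parabolic induction. The theorems are deduced in Section~\ref{fields}.

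\section{Hecke algebras and automorphic induction}\label{smith}

In this section $F$ is any number field, and all homology and cohomology has coefficients in $\F_p$ unless others are displayed. For an extension of $F$, we also write $S$ for the set of places above $S$. We use neatness in the following form: the eigenvalues of an element of $\GL_n(F)\cap gKg^{-1}$ generate a torsion-free group. This holds as soon as $K_S$ is small enough.

Let $\T_n=\T_{F,n}=\bigotimes_{v\notin S}\F_p[T_{v,1},\dots,T_{v,n},T_{v,n}^{-1}]$ be the unramified Hecke algebra modulo $p$, and put
\[P_v(X)=\sum_{i=0}^n(-1)^iq_v^{i(i-1)/2}T_{v,i}X^i.\]
Let $J(K)\subset\T_n$ be the annihilator of $H^*(X_K)$.

Let $\Lambda$ be a power series ring in finitely many variables over a finite field of characteristic $p$, with maximal ideal $\n$. A continuous representation $\rho:G_{F,S}\to\GL_n(\Lambda)$ defines a homomorphism $\psi_\rho:\T_n\to\Lambda$ by $\psi_\rho(P_v(X))=\det(1-X\rho(\Frob_v))$. We call $\rho$ \emph{cohomological} if for every $M$ there is a level $K$ with $\psi_\rho(J(K))\subset\n^M$. Since the graded ring of $\Lambda$ is a domain,
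\begin{equation}\label{eq: roots}
x^e\in\n^{eM}\ \Longrightarrow\ x\in\n^M\qquad(x\in\Lambda).
\end{equation}
This is what allows us to discard nilpotent ideals of bounded exponent.

For a subgroup $C\subset F^\times\cap K$, which is free abelian of rank less than $[F:\Q]$, let $H^*(K,C)$ be the cohomology of the group $\GL_n(F)/C$ with coefficients in the $\F_p$-valued functions on $\GL_n(\A_{F,f})/K$. The Hecke algebra acts through the coefficients, and $H^*(K,1)=H^*(X_K)$.

\begin{lem}\label{lem: exponents}
There is an integer $e$, depending only on $n$ and $F$, such that the following hold for all $T\in\T_n$.
\begin{enumerate}
\item If $K'$ is a level which is normal in $K$ and $T$ kills $H^*(X_{K'})$, then $T^e$ kills $H^*(X_K)$. The same holds with compact supports.
\item If $T$ kills $H^*(K,C)$, then $T^e$ kills $H^*(X_K)$.
\item If $T$ kills $H^*(X_K)$, then $T^{2^i}$ kills $H^i(K,C)$.
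\end{enumerate}
\end{lem}
\begin{proof}
For (1), the Hochschild--Serre spectral sequence of $X_{K'}\to X_K$ has at most $1+\dim X_K$ non-zero rows. For (2) and (3) we use the Hecke-equivariant spectral sequence
\[E_2^{i,j}=H^i(K,C)\otimes H^j(C,\F_p)\Rightarrow H^{i+j}(X_K).\]
It has at most $[F:\Q]$ non-zero rows, which gives (2). The term $E_2^{i,0}$ is filtered by $E_\infty^{i,0}$ and by subquotients of $E_2^{i-r,r-1}$ for $2\leq r\leq i$. By induction on $i$, it is killed by $T$ to the power $1+\sum_{j\leq i-2}2^j\leq2^i$.
\end{proof}

The next lemma is Smith's classical argument, carried out with an operator.

\begin{lem}\label{lem: Smith}
Let $Y$ be a smooth manifold of dimension $D$ and $s$ a diffeomorphism with $s^p=1$. Let $T$ be an endomorphism of the singular chain complex $C(Y)$ which commutes with $s$. Define $\bar T$ on $C(Y^s)$ by applying $T$ and discarding the simplices which are not contained in $Y^s$. Then $\bar T$ is a chain map. If $T$ kills $H_*(Y)$, then $\bar T^{D+1}$ kills $H_*(Y^s)$.
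\end{lem}
\begin{proof}
Let $(\phi,\phi')$ be the pair $(1-s,(1-s)^{p-1})$, in either order. In each degree, $C(Y)$ is the sum of $C(Y^s)$ and a free $\F_p[\Z/p]$-module. Hence $\ker\phi=\phi'C(Y)\oplus C(Y^s)$ as complexes. The subcomplexes $\ker\phi$ and $\phi'C(Y)$ are stable under $T$, and $T$ acts on their quotient as $\bar T$. We obtain $T$-equivariant exact sequences
\begin{gather*}
0\to H_i(\phi'C(Y))\to H_i(\ker\phi)\to H_i(Y^s)\to0,\\
H_{i+1}(\phi C(Y))\to H_i(\ker\phi)\to H_i(Y).
\end{gather*}

We claim that $H_i(\phi C(Y))=0$ for $i>D$. Let $C'\subset C(Y)$ be the simplicial chain complex of the barycentric subdivision of an equivariant triangulation~\cite{illman}. Then $C(Y)/(C'+C(Y^s))$ is an acyclic, bounded below complex of free $\F_p[\Z/p]$-modules, so it is equivariantly contractible. Its image under $\phi$, which is $\phi C(Y)/\phi C'$, is therefore acyclic. This proves the claim.

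Descending induction on $i\leq D$, for both choices of $\phi$ at once, now shows that $T^{D+1-i}$ kills $H_i(\ker\phi)$. The first sequence gives the lemma.
\end{proof}

\begin{thm}\label{thm: induction}
Let $F'=F(\alpha)$ with $\alpha^p\in F^\times$, and suppose that $F'/F$ is unramified at the finite places outside $S$. If $\rho:G_{F',S}\to\GL_n(\Lambda)$ is cohomological, so is $\Ind_{F'}^F\rho$.
\end{thm}

Before the proof we compare the Hecke algebras. Put $N=n[F':F]$. Let $G\simeq\GL_N$ be the group of $F$-linear automorphisms of $F'^n$, and let $H=\mathrm{Res}_{F'/F}\GL_n$ be the centralizer of $\alpha$ in $G$. For $v\notin S$, let $K_v\subset G(F_v)$ be the stabilizer of the lattice $(\mathcal O_{F'}\otimes\mathcal O_{F_v})^n$. The product of these groups is conjugate to the standard one, so we may use it to define levels and the Hecke algebra $\T_{F,N}$.

For $v\notin S$, the valuation of $\alpha^p$ is divisible by $p$. Thus $\alpha=zu$ with $z\in F_v^\times$ and $u^p\in\mathcal O_{F_v}^\times$. As $v\nmid p$, the order $\mathcal O_{F_v}[u]$ is \'etale, so it equals $\mathcal O_{F'}\otimes\mathcal O_{F_v}$. It follows that $\alpha\in F_v^\times K_v$, and that conjugation by $\alpha$ defines an action of $\Z/p$ on $G(F_v)/K_v$ whose fixed points are the lattices stable under $\mathcal O_{F'}$. These form the set $H(F_v)/(K_v\cap H(F_v))$. Restriction of functions from $G$ to $H$ is therefore a ring homomorphism
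\[\Br:\T_{F,N}\to\T_{F',n},\]
because the non-trivial orbits contribute $0$ to a convolution sum in characteristic $p$. This is the Brauer homomorphism of~\cite{TV}.

\begin{lem}\label{lem: Brauer}
We have $\Br(P_v(X))=\prod_{w\mid v}P_w(X^{f_w})$, where $f_w$ is the residue degree of $w$ over $v$. Consequently $\psi_{\Ind\rho}=\psi_\rho\circ\Br$.
\end{lem}
\begin{proof}
Let $T_v(m)$ be the characteristic function of the integral matrices whose determinant has valuation $m$. Tamagawa's identity (Theorem 3.21 of~\cite{shimura}) states that $\sum_{m\geq0}T_v(m)X^m=P_v(X)^{-1}$. The determinant on $G$ restricts to the norm of the determinant on $H$. So the left side restricts to $\prod_{w\mid v}\sum_mT_w(m)X^{f_wm}$, and we apply the identity again over $F'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: induction}]
By Lemma~\ref{lem: Brauer} and~\eqref{eq: roots}, it suffices to find an integer $e$ with the following property: for each level $K'$ for $\GL_n/F'$, there is a level $K$ for $G$ such that $\Br(T)^e\in J(K')$ for all $T\in J(K)$.

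The subgroup of $\prod_{v\in S}G(F_v)$ generated by $K'_S$ and $\alpha$ is compact modulo the centre, so it normalizes arbitrarily small compact open subgroups $K_S$. Choose one so small that $K=K_S\times\prod_{v\notin S}K_v$ is neat and $K_H:=K\cap H(\A_{F,f})$ is contained in $K'$. Then $K_H$ is a level, normal in $K'$, and $\alpha$ normalizes $K$.

Let $\cX=G(F_\infty)/F_\infty^\times K_\infty$, of dimension $D$, and let $C=F^\times\cap K$. Suppose that $\gamma\in G(F)$ fixes a point of $\cX\times G(\A_{F,f})/K$. Then $\gamma$ is semisimple, and the ratios of its eigenvalues are units all of whose conjugates have absolute value $1$. They are roots of unity, hence trivial by neatness, so $\gamma\in C$. Thus $G(F)/C$ acts freely and properly. The isometry $\alpha$ of $\cX$ has finite order, so $\cX^\alpha$ is non-empty and convex. We obtain manifolds
\[Y=G(F)\backslash(\cX\times G(\A_{F,f})/K),\qquad W=H(F)\backslash(\cX^\alpha\times H(\A_{F,f})/K_H),\]
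with $H^*(Y)=H^*(K,C)$ and $H^*(W)=H^*(K_H,C)$. Define $s:Y\to Y$ by $s[x,g]=[x,g\alpha]$. Since $\alpha^p\in F^\times$ acts trivially on $\cX$, we have $s^p=1$.

\emph{The map $W\to Y$ identifies $W$ with a union of components of $Y^s$.} For $h\in H(\A_{F,f})$ we have $s[x,h]=[\alpha^{-1}x,h]$. So $\alpha^{-1}$ is a lift of $s$ to the covering space $\cX\times\{hK\}$, and its fixed set $\cX^\alpha$ covers a component of $Y^s$. It remains to check injectivity. Suppose that $\gamma x=x'$ and $\gamma h=h'k$, where $x,x'\in\cX^\alpha$, $h,h'\in H(\A_{F,f})$, $\gamma\in G(F)$ and $k\in K$. Then $\beta=\gamma\alpha\gamma^{-1}\alpha^{-1}$ fixes $x'$, and
\[\beta h'=h'k\alpha k^{-1}\alpha^{-1}\in h'K.\]
Hence $\beta\in C$. As $\det\beta=1$ and $C$ is torsion-free, $\beta=1$. Thus $\gamma\in H(F)$ and $k\in K_H$.

\emph{Hecke operators.} A singular simplex of $Y$ has the form $[\Delta,g]$, with $\Delta$ a simplex of $\cX$. An element $T\in\T_{F,N}$ acts on $C(Y)$ by
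\[T[\Delta,g]=\sum_yT(y)\,[\Delta,gy],\]
where $y$ runs over the restricted product of the sets $G(F_v)/K_v$, $v\notin S$. The transpose of this action is the usual action on cohomology. It commutes with $s$, because $\alpha\in F_v^\times K_v$ for $v\notin S$. If $[\Delta,h]$ is a simplex of $W$, then $s[\Delta,hy]=[\Delta,h\alpha^{-1}y\alpha]$. So each non-trivial orbit of $y$'s contributes $0$ to the coefficient of any $s$-fixed simplex in $T[\Delta,h]$, while the fixed $y$'s are those coming from $H$. This shows that the operator $\bar T$ of Lemma~\ref{lem: Smith} preserves the direct summand $C(W)$ of $C(Y^s)$, and acts on it as $\Br(T)$.

Now let $T\in J(K)$. By Lemma~\ref{lem: exponents}(3), $T^{2^D}$ kills $H^*(Y)$. By Lemma~\ref{lem: Smith}, $\Br(T)^{2^D(D+1)}$ kills $H^*(W)=H^*(K_H,C)$. By parts (2) and (1) of Lemma~\ref{lem: exponents}, a further bounded power kills $H^*(X_{K'})$. None of the exponents depends on $K'$.
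\end{proof}

\begin{cor}\label{cor: monomial}
Let $L$ be a finite extension of $E$ contained in $E_S(p)$, and let $\chi:G_{L,S}\to\Lambda^\times$ be a continuous character. Then $\Ind_L^F\chi$ is cohomological.
\end{cor}
\begin{proof}
The field $L$ is totally imaginary. By class field theory, $\chi$ modulo $\n^M$ is a character of the finite group $L^\times\backslash\A_{L,f}^\times/K$ for some level $K$. The group algebra of this group acts faithfully on $H^0(X_K)$, so $\chi$ is cohomological.

Every subgroup of a finite $p$-group is reached by a chain of subgroups, each normal of index $p$ in the previous one. By Kummer theory, $L/E$ is therefore a tower of extensions of the kind in Theorem~\ref{thm: induction}. The extension $E/F$ is also of this kind, with $\alpha$ a primitive $2p$-th root of unity.
\end{proof}

\section{Cusp forms and the Borel--Serre boundary}\label{boundary}

In this section we assume $(*)$. We first recall the two results that we use. In both, $e$ is an integer depending only on $n$ and $F$, and $K$ is any level for $\GL_n/F$ with $K_S$ sufficiently small.

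Let $\tilde\T_n$ be the Hecke algebra of $\Sp_{2n}/F$ away from $S$, with coefficients in $\Z_p$. Let $\tilde P_v(X)=1-\tilde t_vX+\cdots$ be the standard Hecke polynomial, of degree $2n+1$. It acts on an eigenform $f$ by $\det(1-X\sigma_f(\Frob_v))$. Let $\Sat:\tilde\T_n\to\T_n$ be the reduction modulo $p$ of the unnormalized Satake transform for the Siegel parabolic.

\begin{thm}[Scholze]\label{thm: Scholze}
There are finitely many eigenforms $f_j$ for $\Sp_{2n}/F$ and an integer $k$, all depending on $K$, with the following property. If the eigenvalue of $\tilde T\in\tilde\T_n$ on each $f_j$ is divisible by $p^k$, then $\Sat(\tilde T)^e$ kills the interior cohomology $H^*_!(X_K)$.
\end{thm}

This is Theorem IV.3.1 of~\cite{scholze} combined with Corollary V.2.4, as in the proof of Corollary V.2.6 there; see also Section 4 of~\cite{CLH}. The second result is proved in Section 3 of~\cite{CLH}, and in the course of the proof of Theorem V.4.1 of~\cite{scholze}. We write $\partial X_K$ for the boundary of the Borel--Serre compactification.

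\begin{prop}\label{prop: boundary}
There are finitely many $\T_n$-modules of the form $V=\bigotimes_iH^*_c(X_{K_i})$ such that, if $T\in\T_n$ kills all of them, then $T^e$ kills $H^*(\partial X_K)$. Here $\prod_i\GL_{n_i}$ is a proper Levi subgroup of $\GL_n$, each $K_i$ is a level for $\GL_{n_i}/F$, and $\T_n$ acts through the unnormalized Satake transform $\T_n\to\bigotimes_i\T_{n_i}$.
\end{prop}

For $v\in\mathcal P$ we have $q_v\equiv1\pmod p$, so the powers of $q_v$ in these transforms disappear. Thus $\Sat(\tilde P_v)=(1-X)P_vP_v^\vee$, where $P_v^\vee$ has constant term $1$ and roots inverse to those of $P_v$, and the transform to a Levi subgroup sends $P_v$ to the product of the polynomials $P_v$ of the factors. Put
\[t_v=T_{v,1}+T_{v,n-1}T_{v,n}^{-1}\in\T_n\qquad(v\in\mathcal P).\]
Then $\Sat(\tilde t_v)=1+t_v$, and the transform to a Levi subgroup sends $t_v$ to the sum of the operators $t_v$ of the factors. For $\rho$ as in Section~\ref{smith}, we have $\psi_\rho(t_v)=\theta_\rho(\Frob_v)$, where
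\[\theta_\rho(g)=\tr\rho(g)+\tr\rho(g^{-1}).\]

\begin{prop}\label{prop: traces}
Let $\rho:G_{F,S}\to\GL_N(\Lambda)$ be cohomological. Let $\cF$ be the set of Eisenstein eigenforms if $\rho(G_{E,S})$ is a pro-$p$ group, and the set of all eigenforms otherwise. If $g,g'\in G_{E,S}$ satisfy $\tr\sigma_f(g)=\tr\sigma_f(g')$ for all $f\in\cF$, then $\theta_\rho(g)=\theta_\rho(g')$.
\end{prop}
\begin{proof}
In the pro-$p$ case, call a maximal ideal $\m\subset\T_n$ \emph{admissible} if $P_v(X)\equiv(1-X)^n$ modulo $\m$ for all $v\in\mathcal P$. In the other case, call every maximal ideal admissible. By the Chebotarev density theorem, there are sequences $v_m,v'_m\in\mathcal P$ with Frobenius elements converging to $g$ and $g'$. For every $n$, put $r_m=t_{v_m}-t_{v'_m}\in\T_n$. We prove the following claim by induction on $n$.

\emph{There is an integer $e_n$ such that, for every level $K$ and every admissible $\m$, the operator $r_m^{e_n}$ kills $H^*(X_K)_\m$ and $H^*_c(X_K)_\m$ for all sufficiently large $m$.}

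We will use that Lemma~\ref{lem: exponents}(1) and Proposition~\ref{prop: boundary} remain true after localizing at $\m$. Indeed, the modules involved are finite, so we may multiply $T$ by an element outside $\m$ which kills their other localizations. In particular we may assume that $K_S$ is sufficiently small. By the long exact sequence of the boundary, it suffices to treat $H^*_!(X_K)_\m$ and $H^*(\partial X_K)_\m$.

Suppose that $H^*_!(X_K)_\m\neq0$. Then $\tilde\m=\Sat^{-1}(\m)$ is a maximal ideal with finite residue field. Take $f_j$ and $k$ as in Theorem~\ref{thm: Scholze}. If the residual system of eigenvalues of $f_j$ has kernel $\tilde\m$, then $f_j\in\cF$. This needs proof only in the pro-$p$ case. There, $\sigma_{f_j}(\Frob_v)$ has residual characteristic polynomial $(1-X)^{2n+1}$ for all $v\in\mathcal P$. By Chebotarev the same holds for every element of $G_{E,S}$, so $f_j$ is Eisenstein. Now choose $u\in\tilde\T_n\setminus\tilde\m$ whose eigenvalue on each of the remaining $f_j$ is divisible by $p^k$. For $f\in\cF$, the eigenvalue of $\tilde t_{v_m}-\tilde t_{v'_m}$ tends to $\tr\sigma_f(g)-\tr\sigma_f(g')=0$. So Theorem~\ref{thm: Scholze} applies to $u(\tilde t_{v_m}-\tilde t_{v'_m})$ for large $m$. As $\Sat(u)\notin\m$, the operator $r_m^e$ kills $H^*_!(X_K)_\m$.

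The boundary is empty if $n=1$. Otherwise, let $V$ be as in Proposition~\ref{prop: boundary}. Over a field, a factor of $(1-X)^n$ with constant term $1$ is a power of $1-X$. Hence $V_\m$ is contained in the sum of the modules $\bigotimes_iH^*_c(X_{K_i})_{\m_i}$ with all $\m_i$ admissible. On these, $r_m$ acts as the sum of the commuting operators $r_m$ of the factors. By induction, its $(\sum_ie_{n_i})$-th power kills $V_\m$ for large $m$. Proposition~\ref{prop: boundary} completes the proof of the claim.

Given $M$, choose a level $K$ with $\psi_\rho(J(K))\subset\n^{e_NM}$. The ideal $\m=\psi_\rho^{-1}(\n)$ is admissible. Modulo $\n^{e_NM}$, the map $\psi_\rho$ factors through $(\T_N/J(K))_\m$, which acts faithfully on $H^*(X_K)_\m$. By the claim and~\eqref{eq: roots}, $\psi_\rho(r_m)\in\n^M$ for large $m$. Passing to the limit gives $\theta_\rho(g)-\theta_\rho(g')\in\n^M$, and $M$ was arbitrary.
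\end{proof}

\section{The fields cut out by cusp forms}\label{fields}

We return to an arbitrary number field $F$. Let $\epsilon$ be the $p$-adic cyclotomic character. The group $\epsilon(G_{E,S})\subset1+2p\Z_p$ is isomorphic to $\Z_p$.

Let $L/F$ be a finite Galois extension with $E\subset L\subset E_S(p)$, and put $\Gamma=\Gal(L/F)$. For $\gamma\in\Gal(L/E)$, let $L_\gamma$ be the fixed field of $\gamma$. Let $A_\gamma$ be the Galois group of the compositum of the $\Z_p$-extensions of $L_\gamma$, a finite free $\Z_p$-module, and let
\[\chi_\gamma:G_{L_\gamma,S}\to A_\gamma\subset\F_p[[A_\gamma]]^\times\]
be the tautological character. By Corollary~\ref{cor: monomial}, $\rho_\gamma=\Ind_{L_\gamma}^F\chi_\gamma$ is cohomological, and $\rho_\gamma(G_{E,S})$ is a pro-$p$ group. We have
\begin{equation}\label{eq: trace}
\tr\rho_\gamma(g)=\sum_x\chi_\gamma(xgx^{-1}),
\end{equation}
summed over the cosets $x\in G_{L_\gamma,S}\backslash G_{F,S}$ with $xgx^{-1}\in G_{L_\gamma,S}$. In particular, $\tr\rho_\gamma(g)$ and $\theta_{\rho_\gamma}(g)$ vanish unless the image of $g$ in $\Gamma$ is conjugate to a power of $\gamma$. The next lemma is a converse, for almost all $g$.

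\begin{lem}\label{lem: generic}
There is a closed subset $Z_L\subset G_{E,S}$ of Haar measure $0$, stable under conjugation by $G_{F,S}$, with the following property. If $g\in G_{E,S}\setminus Z_L$ has image $\gamma$ in $\Gamma$, then $\chi_\gamma(g)$ occurs exactly once among the elements $\chi_\gamma(xgx^{-1})^{\pm1}$, with $x$ as in~\eqref{eq: trace}. In particular, $\tr\rho_\gamma(g)\neq0$ and $\theta_{\rho_\gamma}(g)\neq0$.
\end{lem}
\begin{proof}
Let $Z_L$ be the set of $g$ for which $\chi_\gamma(g)$ occurs more than once. It is closed and stable under conjugation, and we must show that it has measure $0$. Fix $\gamma$, so that $g$ runs over a coset of $G_{L,S}$.

On $G_{L_\gamma,S}$ the character $\epsilon$ factors through $A_\gamma$. So an equality $\chi_\gamma(g)=\chi_\gamma(xgx^{-1})^{-1}$ forces $\epsilon(g)=1$, which happens on a set of measure $0$.

Now fix $x$ whose image in $\Gamma$ normalizes $\langle\gamma\rangle$ and does not belong to it. As $g$ varies in the coset, the function $\chi_\gamma(xgx^{-1})\chi_\gamma(g)^{-1}$ is a translate of the homomorphism $G_{L,S}\to A_\gamma$ given by the same formula. Since $A_\gamma$ is torsion-free, its fibres have measure $0$ provided that this homomorphism is non-trivial. Put $V=A_1\otimes_{\Z_p}\Q_p$, a representation of $\Gamma$. Then $A_\gamma\otimes_{\Z_p}\Q_p$ is the space of $\gamma$-coinvariants of $V$. Writing $N_\gamma$ for the sum of the elements of $\langle\gamma\rangle$, we have to show that $N_\gamma(x-1)$ is non-zero on $V$.

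By class field theory, $V$ is the cokernel of a map $\mathcal O_L^\times\otimes\Q_p\to L\otimes\Q_p$. The target is $\Q_p[\Gamma]^{[F:\Q]}$. By Dirichlet's theorem, the source embeds in
\[\bigoplus_{v\text{ real}}\Q_p[\Gamma](1+c_v)\ \oplus\bigoplus_{v\text{ complex}}\Q_p[\Gamma],\]
where $v$ runs over the infinite places of $F$ and $c_v$ is a complex conjugation at $v$. By semisimplicity, $V$ contains $\Q_p[\Gamma]$ if $F$ has a complex place, and $\Q_p[\Gamma](1-c_v)$ if $F$ has a real place $v$. In the first case we are done, since $x\notin\langle\gamma\rangle$. In the second, $c_v\notin\langle\gamma\rangle$ because $E$ is totally imaginary. The coefficient of the identity in
\[N_\gamma(x-1)(1-c_v)=N_\gamma(x+c_v-1-xc_v)\]
is then $-1$ or $-2$, so we are done again.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: fields}]
(1) The compositum is contained in $E_S(p)$, by the definition of an Eisenstein eigenform. Conversely, let $\nu\in G_{E,S}$ lie in the kernel of $\sigma_f$ for all Eisenstein $f$, and let $L$ be as above. Choose $g\in G_{L,S}\setminus Z_L$. Proposition~\ref{prop: traces} and Lemma~\ref{lem: generic} give
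\[\theta_{\rho_1}(g\nu)=\theta_{\rho_1}(g)\neq0.\]
But $\theta_{\rho_1}$ vanishes outside $G_{L,S}$. So $\nu$ fixes $L$, and since $L$ was arbitrary it fixes $E_S(p)$.

(2) Let $\nu\in G_{E,S}$ lie in the kernel of every $\sigma_f$. By (1), it belongs to the subgroup $B\subset G_{E,S}$ fixing $E_S(p)$. We must show that $\eta(\nu)=1$ for every continuous character $\eta$ of $B$ of finite order. The group $B$ has no non-trivial $p$-quotient, so $\eta$ has order prime to $p$, and we may take its values in a finite field $\F$ of characteristic $p$. It extends to a character $\eta:G_{L,S}\to\F^\times$ for some $L$ as above.

By Corollary~\ref{cor: monomial}, $\rho=\Ind_L^F(\eta\chi_1)$ is cohomological over $\F[[A_1]]$. Hence $\theta_\rho(g\nu)=\theta_\rho(g)$ for all $g\in G_{L,S}$, by Proposition~\ref{prop: traces}. On $G_{L,S}$, the function $\theta_\rho$ is the sum of the $\Gamma$-conjugates of $\eta\chi_1$ and their inverses. The pro-$p$ part of $\eta\chi_1$ is $\chi_1$, so Lemma~\ref{lem: generic} shows that $\eta\chi_1$ occurs exactly once in this sum. By linear independence of characters, $(\eta\chi_1)(\nu)=1$. Therefore $\eta(\nu)=1$.
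\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: reciprocity}]
Choose $j$ so that $U_0=\{g\in G_{E,S}:\epsilon(g)\equiv1\bmod p^j\}$ has measure less than $\delta/2$. Write $[L:E]=p^a$, put $k=j+a$, and replace $L$ by $L(\mu_{p^k})$. If $g\in G_{E,S}\setminus U_0$, then $\epsilon(g)$ has order at least $p^a$ modulo $p^k$. Hence $\epsilon$ modulo $p^k$ is injective on the subgroup of $\Gamma$ generated by $g$. So if $g'$ is conjugate in $\Gamma$ to a power of $g$, and $\epsilon(g')\equiv\epsilon(g)\pmod{p^k}$, then $g'$ is conjugate to $g$ in $\Gamma$.

Let $U$ be the union of $U_0$ and the product of $Z_L$ with a small open normal subgroup of $G_{F,S}$. It is open, closed and stable under conjugation, and we can arrange that its measure in $G_{E,S}$ is less than $\delta$. Let $\mathcal Z$ be the set of $v\in\mathcal P$ with $\Frob_v\in U$.

(1) For each $\gamma\in\Gal(L/E)$, the function $\tr\rho_\gamma$ has no zero on the compact set of $g\in G_{E,S}\setminus U$ with image $\gamma$. So for some $M$ it has no zero there modulo $\n^M$. Choose a level $K_\gamma$ with $\psi_{\rho_\gamma}(J(K_\gamma))\subset\n^M$. These will be our levels. Let $v$ and $v'$ be as in the statement, and let $\gamma$ be the image of $\Frob_v$. Since $T_{v,1}-T_{v',1}\in J(K_\gamma)$, we get $\tr\rho_\gamma(\Frob_{v'})\neq0$. So $\Frob_{v'}$ is conjugate in $\Gamma$ to a power of $\gamma$, and therefore to $\gamma$.

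(2) Consider the compact set of pairs $(g,g')\in(G_{E,S}\setminus U)\times G_{E,S}$ which satisfy $\epsilon(g)\equiv\epsilon(g')\pmod{p^k}$ and are not conjugate in $\Gamma$. For such a pair, let $\gamma$ be the image of $g$. Then $\theta_{\rho_\gamma}(g)\neq0$ and $\theta_{\rho_\gamma}(g')=0$. By Proposition~\ref{prop: traces}, some Eisenstein eigenform $f$ has $\tr\sigma_f(g)\neq\tr\sigma_f(g')$. By compactness, finitely many Eisenstein eigenforms separate all such pairs modulo a fixed power of $p$. It remains to increase $k$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor: KW}]
Let $F$ be the maximal totally real subfield of the CM field $L_0(\mu_{2p})$. It is Galois and solvable over $\Q$, and $E=L_0(\mu_{2p})$. Choose $S$ satisfying $(*)$ and containing the places above the primes ramified in $L$. Then $L_1\subset E_S(p)$. By Theorem~\ref{thm: fields}(2), $L$ is contained in the compositum of $E$ and the fields cut out by finitely many $\sigma_f$.

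Each $\sigma_f$ is a direct sum of cyclotomic twists of representations $\sigma_\Pi$, where $\Pi$ is a regular $L$-algebraic cuspidal representation of a general linear group over $F$ (see the proof of Corollary V.1.7 of~\cite{scholze}). The character $\epsilon$ comes from $\GL_1/\Q$. So it suffices to reach the field cut out by one such $\sigma_\Pi$, which contains $F$.

We use the standard device of twisting before inducing. Let $F'$ be the compositum of $F$ with an imaginary quadratic field, chosen so that the base change $\Pi_{F'}$ is cuspidal. Choose an algebraic Hecke character $\xi$ of the CM field $F'$ whose Hodge--Tate weights at the various embeddings are so far apart that the weights of $\Pi_{F'}\otimes\xi$, taken over all embeddings together, are pairwise distinct. Induce $\xi$ and $\Pi_{F'}\otimes\xi$ down to $\Q$, along a tower of cyclic extensions of prime degree. At each step, the representation differs from its Galois conjugates in its infinitesimal character, so its automorphic induction is cuspidal (Chapter III of~\cite{AC}). We obtain regular $L$-algebraic cuspidal representations over $\Q$, with Galois representations
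\[\Ind_{F'}^\Q\sigma_\xi\qquad\text{and}\qquad\Ind_{F'}^\Q(\sigma_\Pi|_{F'}\otimes\sigma_\xi).\]
An element in the kernel of both fixes $F'$ and acts trivially in $\sigma_\xi$ and in $\sigma_\Pi|_{F'}\otimes\sigma_\xi$. It therefore lies in the kernel of $\sigma_\Pi$.
\end{proof}

\end{document}
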